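\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\fA}{\mathfrak{A}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\spec}{spec}

\begin{document}

\title[Enhanced Dissipation for Stationary Flows]{Exponential Mixing and Enhanced Dissipation for Stationary Flows via an Invariance Principle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a Furstenberg--Ledrappier criterion for passive scalars. Let a smooth incompressible flow on $\T^d$, with integrable Lipschitz norm, be driven by a stationary ergodic sequence of sublinear memory. Every finite-valued sequence and every Markov sequence has sublinear memory. Unless the flow carries an invariant structure that can be read off both from its past and from its future, it almost surely mixes exponentially, uniformly in the diffusivity $\nu$, and dissipates on the optimal timescale $|\log\nu|$. No independence and no rate of decorrelation is assumed. We deduce the same conclusion for every such stationary ergodic flow, whatever its memory, whose law is quasi-invariant under short Cameron--Martin shifts along finitely many vector fields satisfying a H\"ormander condition.
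\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

On the torus $\T^d=(\mathbb{R}/2\pi\mathbb{Z})^d$, $d\geq2$, we study the advection-diffusion equation
\begin{equation}\label{eq:main}
\begin{cases}
\partial_t f+u\cdot\nabla f=\nu\Delta f,\\
f(0)=f_0.
\end{cases}
\end{equation}
Here $u=u(t,x)$ is a random divergence-free field, $\nu\in[0,1]$, and $f_0$ lies in the space $L^2_0$ of complex square-integrable functions of zero mean. We write $S_\nu(t,s)$ for the solution operator from time $s$ to time $t$, and $S_\nu(t)=S_\nu(t,0)$.

The field is driven by a stationary ergodic sequence $X=(X_n)_{n\in\mathbb{Z}}$ with values in a standard Borel space. By this we mean that $u(n+t,x)=v(X_n;t,x)$ for $0\leq t<1$, where $v$ is a measurable map into $\bigcap_kL^1(0,1;C^k)$. Our only moment assumption is
\begin{equation}\label{eq:moment}
\E\Lambda<\infty,\qquad \Lambda:=\int_0^1\|\nabla u(t)\|_{L^\infty}\dd t .
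\end{equation}
Let $X_{[a,b)}=(X_i)_{a\leq i<b}$. We say that $X$ has \emph{sublinear memory} if, for some integer $L\geq0$, the conditional mutual information satisfies
\begin{equation}\label{eq:memory}
I\big(X_{(-\infty,0)};X_{[L,n)}\,\big|\,X_{[0,L)}\big)=o(n)\qquad\text{as }n\to\infty.
\end{equation}
This is not a decorrelation assumption. It holds for \emph{every} finite-valued sequence, and so for any finite-valued observable of any ergodic system. It also holds for \emph{every} Markov sequence.

Stirring can make solutions of \eqref{eq:main} decay long before the diffusive time $\nu^{-1}$. The steady flows with this property were characterised in \cite{CKRZ08}. For shear flows the enhanced timescale is a power of $\nu$ \cite{BCZ17}. Villringer \cite{Vil24} gave a short proof of this fact with the Malliavin calculus, that is, by perturbing the noise in Cameron--Martin directions. The shortest timescale available under \eqref{eq:moment} is $|\log\nu|$, and one expects any sufficiently random flow to attain it by mixing exponentially. Exponential mixing, and in many cases the logarithmic timescale, has been proved for white-in-time flows \cite{DKK04}, for the stochastic Navier--Stokes equations \cite{BBPS22,BBPS21,CR24}, and for independently sampled shears \cite{BCZG23,Coo23,CIS25,Mel26}. These proofs establish geometric ergodicity of a two-point Markov process. A second, microlocal approach proves that a negative Sobolev norm contracts in expectation \cite{BFPS24,DD25,DDZ26,ACF26}. Both approaches need a Markov structure, and both pass through exponential bounds in expectation. For a general stationary flow such bounds are false, since the flow may pause for periods with heavy tails.

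Lyapunov exponents are understood in much greater generality. Furstenberg's theorem \cite{Fur63} was extended to stationary products of matrices by Ledrappier \cite{Led86}, following work of Kotani \cite{Kot84}, and to diffeomorphisms by Avila and Viana \cite{AV10}. The resulting \emph{invariance principle} says that the exponents can all vanish only if there is an invariant family of measures determined both by the past and by the future. We prove a statement of the same kind for the solution operator of \eqref{eq:main}.

Let $T$ be the shift, so that $X_n\circ T=X_{n+1}$, and put $\cP_n=\sigma(X_i:i<n)$ and $\cF_n=\sigma(X_i:i\geq n)$. Call a random variable \emph{shared} if, up to null sets, it is both $\cP_0$-measurable and $\cF_0$-measurable. A volume-preserving diffeomorphism $\Phi$ acts on $L^2_0$ and on the cosphere bundle $S^*\T^d=\T^d\times\mathbb{S}^{d-1}$ by
\[
U_\Phi f=f\circ\Phi^{-1},\qquad
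\widehat\Phi(x,\xi)=\left(\Phi(x),\frac{D\Phi(x)^{-\top}\xi}{|D\Phi(x)^{-\top}\xi|}\right).
\]
We denote by $\Phi_n$ the flow map of $u$ from time $n$ to time $n+1$, and set $U_n=U_{\Phi_n}=S_0(n+1,n)$.

\begin{theorem}\label{thm:main}
Assume \eqref{eq:moment} and \eqref{eq:memory}, and suppose that neither of the following exists:
\begin{enumerate}[label=\textup{(\alph*)}]
\item a shared random finite-dimensional subspace $\{0\}\neq V\subset L^2_0$ with $V\circ T=U_0V$ almost surely;
\item a shared random probability measure $\mu$ on $S^*\T^d$ with $\mu\circ T=(\widehat\Phi_0)_*\mu$ almost surely.
\end{enumerate}
Then there are a deterministic $\gamma>0$ and a finite random variable $D$, both independent of $\nu$, such that almost surely, for all $t\geq0$,
\begin{align}
\|S_\nu(t)\|_{H^1\to H^{-1}}&\leq De^{-\gamma t}&&\text{for all }\nu\in[0,1],\label{eq:mixing}\\
\|S_\nu(t)\|_{L^2_0\to L^2_0}&\leq D\nu^{-1}e^{-\gamma t}&&\text{for all }\nu\in(0,1].\label{eq:dissipation}
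\end{align}
\end{theorem}

\begin{remark}
By \eqref{eq:dissipation}, the $L^2$ norm of every solution is halved by a time $O(|\log\nu|)$. This order is optimal, by \eqref{eq:energy} below and the ergodic theorem. If the past and the future have no common information, as for an i.i.d.\ sequence, then $V$ and $\mu$ are non-random. The criterion then depends only on the support of the law of $\Phi_0$, which may be finite.
\end{remark}

To rule out (a) and (b) it is enough to be able to modify the present without touching the past or the future. This leads to a result in which \eqref{eq:memory} no longer appears. Let $\sigma_1,\dots,\sigma_J$ be linearly independent, smooth, divergence-free fields on $\T^d$, and consider the following condition.
\begin{enumerate}[label=(H)]
\item The flows of $\sigma_1,\dots,\sigma_J$ have no common invariant probability measure on $S^*\T^d$, and no common invariant finite-dimensional subspace $\{0\}\neq V\subset L^2_0$.
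\end{enumerate}

\begin{theorem}\label{thm:CM}
Let $u$ be any random divergence-free field with paths in $\bigcap_kL^1_{\mathrm{loc}}(\mathbb{R};C^k)$ that is stationary and ergodic under integer time shifts and satisfies \eqref{eq:moment}. Assume \textup{(H)}. Suppose that for each $\eta>0$ there is a smooth probability density $h$, supported in $(0,\eta)$, such that the laws of $u$ and $u+ah(t)\sigma_j(x)$ are equivalent for all $a\in\mathbb{R}$ and all $j$. Then \eqref{eq:mixing} and \eqref{eq:dissipation} hold.

Moreover, \textup{(H)} is satisfied in each of the following cases.
\begin{enumerate}[label=\textup{(\roman*)}]
\item The lifts of the $\sigma_j$ to $T^*\T^d\setminus0$ and their Lie brackets span every tangent space.
\item $J=d$ and $\sigma_i=w_i(x_{i+1})e_i$, with indices modulo $d$, where each profile $w_i$ has finitely many critical points, and $w_i'(x_{i+1})\neq0$ for all $i$ at every common zero $x$ of $\sigma_1,\dots,\sigma_d$.
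\end{enumerate}
\end{theorem}

On $\T^2$, for example, it suffices that the amplitudes of the two modes $\sin(x_2)e_1$ and $\sin(x_1)e_2$ can be perturbed locally in time. The rest of the field is arbitrary and may be correlated with these amplitudes. The simplest instance is $u=u_0+\sum_ja_j(t)\sigma_j$, where $u_0$ is any field with the regularity and ergodicity above, and the $a_j$ are stationary Gaussian processes independent of $u_0$ and of each other. The Cameron--Martin theorem, applied with a Gevrey function $h$, gives the required equivalence whenever the spectral densities are bounded below by a positive multiple of $e^{-|\tau|^\beta}$ for some $\beta<1$. The correlations may decay arbitrarily slowly.

Our last result concerns Pierrehumbert's model \cite{Pie94}, for which the case of independent uniform phases is due to \cite{BCZG23,CIS25}.

\begin{theorem}\label{thm:P}
Let $d=2$ and $\mathsf{A}\neq0$. Let $u=\mathsf{A}\sin(x_2+\theta_n)e_1$ for $t\in[n,n+\frac12)$ and $u=\mathsf{A}\sin(x_1+\theta_n')e_2$ for $t\in[n+\frac12,n+1)$, where $(\theta_n,\theta_n')$ is stationary and ergodic. Let $\varrho$ be either Lebesgue measure on $\T$ or counting measure on a finite subset of $\T$ with at least three points. If the conditional law of each phase, given all the others, is almost surely equivalent to $\varrho$, then \eqref{eq:mixing} and \eqref{eq:dissipation} hold.
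\end{theorem}

\begin{remark}
Neither alternative in Theorem \ref{thm:main} can be omitted. Under (a), Poincar\'e recurrence shows that a solution with $\nu=0$ and $f_0\in V$ returns infinitely often to a compact subset of $L^2_0$, so it does not mix.

For (b), let $\sigma_i=w_i(x_{i+1})e_i$ have a common zero at which some $w_i'$ vanishes, and let $u=\sum_ia_i(t)\sigma_i$ with stationary integrable amplitudes. The linearisations of the $\sigma_i$ at this point are simultaneously strictly triangular. For every $\delta>0$ there is therefore a norm in which the distance to the zero grows at rate at most $\delta|a(t)|$, as long as it is small. A ball of radius comparable to $e^{-C\delta t}$ thus stays in a fixed small ball up to time $t$, and \eqref{eq:mixing} fails. Hence the condition on common zeros in (ii) is necessary. If one of the $\sigma_i$ is chosen independently and uniformly on each unit time interval, and the $w_i$ have finitely many critical points, then Lemma \ref{lem:shear} shows that (a) does not occur.
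\end{remark}

\begin{remark}
Unlike the works cited above, we obtain no moments of $D$. We also make no claim about the Navier--Stokes equations. For time-periodic flows every variable is shared and (b) always occurs, so our results say nothing about them.
\end{remark}

\subsection{Preliminaries}
We collect three groups of standard facts. Throughout, $\|\cdot\|$ denotes the $L^2$ norm or the operator norm, and $\|\cdot\|_1$ and $\|\cdot\|_2$ denote the trace and Hilbert--Schmidt norms. We put $\|f\|_{H^1}=\|\nabla f\|$ on functions of zero mean, and $H^{-1}$ is the dual space.

\emph{Energy estimates.} Set $\Gamma(s,t)=\exp\int_s^t\|\nabla u\|_{L^\infty}$. Solutions of \eqref{eq:main} satisfy
\begin{equation}\label{eq:energy}
\|f(s)\|^2-\|f(t)\|^2=2\nu\int_s^t\|\nabla f\|^2,\qquad \|\nabla f(t)\|\leq\Gamma(s,t)\|\nabla f(s)\|.
\end{equation}
The adjoint evolution has the same form and obeys the same bounds. Consequently
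\begin{equation}\label{eq:smoothing}
\begin{gathered}
\|S_\nu(t,s)\|_{H^{-1}\to H^{-1}}\leq\Gamma(s,t),\\
\|S_\nu(n+1,n)\|_{L^2\to H^1},\ \|S_\nu(n+1,n)\|_{H^{-1}\to L^2}\leq\nu^{-1/2}\Gamma(n,n+1).
\end{gathered}
\end{equation}
Duhamel's formula reads
\[
\langle(S_\nu(t)-S_{\nu'}(t))\varphi,\psi\rangle=(\nu'-\nu)\int_0^t\langle\nabla S_{\nu'}(s)\varphi,\nabla S_\nu(t,s)^*\psi\rangle\dd s .
\]
Together with \eqref{eq:energy}, it gives
\begin{equation}\label{eq:nu}
\|S_\nu(t)-S_{\nu'}(t)\|\leq\frac{|\nu-\nu'|}{2\sqrt{\nu\nu'}},\qquad
\|S_\nu(t)-S_0(t)\|_{H^1\to L^2}\leq\sqrt{\nu t}\,\Gamma(0,t).
\end{equation}

\emph{States.} Let $\Psi^0$ be the algebra of classical pseudodifferential operators of order zero, compressed to $L^2_0$, and let $\fA$ be its norm closure. We use the following facts; see \cite{See65} and \cite[\S18.1]{Hor85}. Elements of $\Psi^0$ are bounded on $H^1$. The algebra $\fA$ is a separable unital $C^*$-algebra containing the compact operators, and the principal symbol $A\mapsto a$ identifies its quotient by the compact operators with $C(S^*\T^d)$. If $\Phi$ is a smooth volume-preserving diffeomorphism and $A\in\fA$, then $U_\Phi^*AU_\Phi$ lies in $\fA$ and has symbol $a\circ\widehat\Phi$. This operator depends norm-continuously on $\Phi$ in the $C^\infty$ topology.

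A \emph{state} is a positive linear functional $\omega$ on $\fA$ with $\omega(\mathrm{Id})=1$. Restricting $\omega$ to the compact operators, one sees that it has a unique decomposition
\begin{equation}\label{eq:state}
\omega(A)=\tr(\rho A)+\int_{S^*\T^d}a\dd\mu ,
\end{equation}
where $\rho\geq0$ is of trace class, $\mu$ is a nonnegative measure, and $\tr\rho+\mu(S^*\T^d)=1$. The second part is a microlocal defect measure in the sense of \cite{Ger91,Tar90}. Diffeomorphisms act on states by $\Phi_*\omega(A)=\omega(U_\Phi^*AU_\Phi)$, which sends $(\rho,\mu)$ to $(U_\Phi\rho U_\Phi^*,\widehat\Phi_*\mu)$.

Call a random state \emph{equivariant} if $\omega\circ T=(\Phi_0)_*\omega$ almost surely. In that case $\tr\rho$ is constant, by ergodicity. Suppose that $\omega$ is also shared. If $\tr\rho>0$, the top eigenspace of $\rho$ is as in (a), and otherwise $\mu$ is as in (b). Conversely, each of (a) and (b) defines such a state. The hypothesis of Theorem \ref{thm:main} is therefore that
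\begin{equation}\label{eq:nostate}
\text{there is no shared equivariant random state.}
\end{equation}

\emph{Information.} Let $r_N$ be the density of the conditional law of $X_{(-\infty,0)}$ given $X_{[0,N+L)}$ with respect to its conditional law given $X_{[0,L)}$. We regard $r_N$ as a $\cP_{N+L}$-measurable random variable. By definition, \eqref{eq:memory} says that $r_N$ exists and $\E\log r_N=o(N)$. Since $\PP(r_N<e^{-y})\leq e^{-y}$, it follows that
\begin{equation}\label{eq:logr}
\E\log_+r_N=o(N).
\end{equation}

For a Markov sequence we may take $L=1$ and $r_N=1$. Next, suppose that
\begin{equation}\label{eq:digits}
X_n=(Y_n,\zeta_n),\quad\text{where $\zeta_n$ is finite-valued and each $Y_n$ determines the whole sequence $Y$.}
\end{equation}
For $L=1$, the chain rule expresses the left side of \eqref{eq:memory} as
\[
\sum_{k=1}^{n-1}\Big(H(\zeta_0\mid Y,\zeta_{[-k,0)})-H(\zeta_0\mid Y,\zeta_{(-\infty,0)})\Big),
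\]
where $H$ denotes Shannon entropy. The summands tend to zero by martingale convergence, so \eqref{eq:memory} holds. Taking $Y$ constant covers all finite-valued sequences.

\subsection{Main ideas of the proof}
We wish to show that $\langle S_\nu(n)\varphi,\psi\rangle$ is exponentially small. For this it is enough that the random vector $g_n=S_\nu(n)\varphi$ be spread over exponentially many orthogonal directions, in the sense that its covariance operator has only small eigenvalues.

Consider the covariance of $g_j$ conditioned on the future $X_j,X_{j+1},\dots$. As $j$ increases, the operator is conjugated by contractions and then averaged, so its eigenvalues can only spread out. If they hardly spread over a long time block, an entropy inequality shows that the state $A\mapsto\langle Ag_j,g_j\rangle$ is, on average, almost unaffected by the recent past once the future is given. On the other hand $g_j$ is a function of the past. We would then be close to having a shared equivariant state. This is the mechanism of \cite{Led86}, with operators in place of measures. For independent sequences it is related to Bekka's amenable representations \cite{Bek90}. We make the argument quantitative by using the Hahn--Banach theorem to turn \eqref{eq:nostate} into an operator inequality.

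Such an argument shows only that a fixed fraction of $g_j$ spreads during each block, whereas an exponential bound has to control parts of the solution that are exponentially small. It also applies only to typical blocks, and we know nothing about how rare the others are. To deal with the first point, we split the solution after each block into a part that has lost mass and a part that has spread, and we iterate on both. To deal with the second, we multiply the solution by a small weight on each atypical block. The weights do not depend on the solution or on $\nu$, so Birkhoff's theorem controls their product almost surely.

\section{Proof of the Main Results}

We first deduce Theorem \ref{thm:main} from a splitting lemma for a single time block. That lemma is proved in Section \ref{sec:splitting}, and Theorems \ref{thm:CM} and \ref{thm:P} are proved in Section \ref{sec:applications}. In the first two subsections we assume \eqref{eq:moment}, \eqref{eq:memory} and \eqref{eq:nostate}. We write $g\otimes g$ for the operator $\psi\mapsto\langle\psi,g\rangle g$.

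\subsection{Proof of Theorem \ref{thm:main}}
Let $m,\lambda>0$. A \emph{packet} at time $n$, of mass $m$ and height $\lambda$, is a $\cP_{n+L}$-measurable random vector $g\in L^2_0$ such that
\[
\E\|g\|^2\leq m,\qquad \E\big[g\otimes g\,\big|\,X_{[n,n+L)}\big]\leq\lambda\,\mathrm{Id}\quad\text{almost surely.}
\]
If $g$ is a packet at time $0$, the definition of $r_N$ gives, for every $R>0$,
\begin{equation}\label{eq:height}
\E\big[\one_{\{r_N\leq R\}}\,g\otimes g\,\big|\,X_{[0,N+L)}\big]\leq R\lambda\,\mathrm{Id}.
\end{equation}
The operator $S_\nu(N)$ is a contraction that depends only on $X_{[0,N)}$. Hence, for every event $B\in\cP_{N+L}$ contained in $\{r_N\leq R\}$,
\begin{equation}\label{eq:crude}
\one_BS_\nu(N)g\ \text{ is a packet at time $N$, of mass $m$ and height $R\lambda$.}
\end{equation}
The key lemma improves on this for typical blocks.

\begin{lemma}\label{lem:split}
There are constants $c,\kappa\in(0,1)$ and events $G_N\in\cP_{N+L}$ with $\PP(G_N)\to1$ such that the following holds for all large $N$. Let $\varepsilon\in(0,c]$ and $G=G_N\cap\{r_N\leq e^{\varepsilon N}\}$. For every $\nu\in[0,1]$ and every packet $g$ at time $0$, of mass $m$ and height $\lambda$, we can write
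\[
\one_GS_\nu(N)g=g'+g'',
\]
where $g'$ is a packet at time $N$ of mass $(1-\kappa)m$ and height $e^{\varepsilon N}\lambda$, and $g''$ is a packet at time $N$ of mass $m$ and height $e^{-cN}\lambda$.
\end{lemma}

Taking this for granted, we obtain a weighted second moment bound.

\begin{lemma}\label{lem:weighted}
There are an integer $N$ and a random variable $w\in(0,1]$ with $\E\log(1/w)<\kappa/32$ that have the following property. For $0\leq n_0<N$ and $k\geq0$, set $W_{n_0,k}=\prod_{i=0}^{k-1}w\circ T^{n_0+iN}$. Then for all $\nu\in[0,1]$ and all unit vectors $\varphi,\psi\in L^2_0$,
\[
\Big(\E\big|W_{n_0,k}\langle S_\nu(n_0+kN)\varphi,\psi\rangle\big|^2\Big)^{1/2}\leq e^{-\kappa k/8}.
\]
\end{lemma}

\begin{proof}
Define $b>0$ by $e^{-bc/2}=\kappa/32$, and then fix $\varepsilon\in(0,c]$ with $e^{b\varepsilon/2}\leq1+\kappa/16$. Put
\[
\ell=\Big\lfloor\frac{\log_+r_N}{\varepsilon N}\Big\rfloor,\qquad w=\one_G+\frac{\kappa}{64}e^{-\ell}\,\one_{G^c}.
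\]
By \eqref{eq:logr}, $\E\ell\to0$ and $\PP(G^c)\to0$ as $N\to\infty$. We may therefore fix $N\geq2b$ so large that Lemma \ref{lem:split} applies and $\E\log(1/w)<\kappa/32$. Let $s=b/N\leq\frac12$, and define the \emph{size} of a packet of mass $m$ and height $\lambda$ to be $(m^{1-s}\lambda^s)^{1/2}$.

For a packet $g$ at time $0$ we have
\[
wS_\nu(N)g=g'+g''+\sum_{l\geq0}\frac{\kappa}{64}e^{-l}\,\one_{G^c\cap\{\ell=l\}}S_\nu(N)g .
\]
Every term on the right is a packet at time $N$. For the terms of the sum this follows from \eqref{eq:crude} with $R=e^{(l+1)\varepsilon N}$. The sum of all the sizes, divided by the size of $g$, is at most
\begin{align*}
(1-\kappa)^{1/4}e^{b\varepsilon/2}+e^{-bc/2}+\frac{\kappa}{64}\sum_{l\geq0}e^{-l}e^{(l+1)b\varepsilon/2}
&\leq\Big(1-\frac{3\kappa}{16}\Big)+\frac{\kappa}{32}+\frac{\kappa}{32}\\
&=1-\frac{\kappa}{8}.
\end{align*}
By stationarity, the same holds for packets at any other time.

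Now $S_\nu(n_0)\varphi$ is a packet at time $n_0$ of mass $1$ and height $1$. After $k$ steps, $W_{n_0,k}S_\nu(n_0+kN)\varphi$ is a countable sum of packets of total size at most $e^{-\kappa k/8}$, and only finitely many of them are nonzero at each sample point. Any packet satisfies
\[
\E|\langle g,\psi\rangle|^2\leq\min(m,\lambda)\leq m^{1-s}\lambda^s,
\]
so the claim follows from Minkowski's inequality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Birkhoff's theorem for $T^N$, the limit of $k^{-1}\log(1/W_{n_0,k})$ exists almost surely for each $n_0$. By ergodicity of $T$, the average of these $N$ limits is $\E\log(1/w)$. Almost surely, then, there is an $n_0$ such that
\begin{equation}\label{eq:offset}
W_{n_0,k}\geq e^{-\kappa k/32}\qquad\text{for all large }k.
\end{equation}

Let $\delta=\kappa/(64d)$, and let $P_k$ be the projection onto the Fourier modes $0<|p|\leq e^{\delta k}$. Consider the finite set of diffusivities
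\[
\mathcal{N}_k=\{0\}\cup\big\{\exp(-le^{-\delta k}):\ l\in\mathbb{Z},\ 0\leq l\leq k^2e^{\delta k}\big\}.
\]
Let $M_{n_0,k}$ be the largest modulus of a matrix entry of $P_kS_\nu(n_0+kN)P_k$ in the orthonormal Fourier basis, over all $\nu\in\mathcal{N}_k$. This is a maximum of at most $Ck^2e^{(2d+1)\delta k}$ terms, so Lemma \ref{lem:weighted} gives
\[
\E(W_{n_0,k}M_{n_0,k})\leq Cke^{\kappa k/32}e^{-\kappa k/8}.
\]
By the Borel--Cantelli lemma, almost surely $W_{n_0,k}M_{n_0,k}\leq e^{-\kappa k/16}$ for every $n_0$ and all large $k$. Choose $n_0$ as in \eqref{eq:offset} and write $t_k=n_0+kN$. For large $k$ we have $M_{n_0,k}\leq e^{-\kappa k/32}$, and so
\[
\|S_\nu(t_k)\|_{H^1\to H^{-1}}\leq\|P_kS_\nu(t_k)P_k\|+2e^{-\delta k}\leq Ce^{d\delta k}e^{-\kappa k/32}+2e^{-\delta k}\leq Ce^{-\delta k}
\]
for all $\nu\in\mathcal{N}_k$.

The first bound in \eqref{eq:nu} extends this estimate to all $\nu\in[e^{-k^2},1]$. Since $\log\Gamma(0,t_k)=O(k)$ almost surely, the second bound in \eqref{eq:nu} extends it to $\nu\leq e^{-k^2}$. Moreover $\log\Gamma(t_k,t_{k+1})=o(k)$ almost surely, by \eqref{eq:moment}. The first line of \eqref{eq:smoothing} therefore covers the intermediate times, and we obtain \eqref{eq:mixing} with $\gamma=\delta/(2N)$.

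Finally, for an integer $n\geq2$ write $S_\nu(n)=S_\nu(n,n-1)S_\nu(n-1,1)S_\nu(1,0)$. We apply \eqref{eq:smoothing} to the outer factors and \eqref{eq:mixing} to the middle one, which gives
\[
\|S_\nu(n)\|\leq\nu^{-1}\Gamma(n-1,n)\Gamma(0,1)(D\circ T)e^{-\gamma(n-2)}.
\]
Since $\log\Gamma(n-1,n)=o(n)$ and $\|S_\nu(t)\|$ is nonincreasing in $t$, we obtain \eqref{eq:dissipation} after halving $\gamma$ and enlarging $D$.
\end{proof}

\subsection{Proof of the splitting lemma}\label{sec:splitting}
We start with the dual form of \eqref{eq:nostate}. Let $\mathcal{Z}$ be the real linear span of the random operators of the three types
\begin{equation}\label{eq:types}
\big(F-\E[F\mid\cP_0]\big)A,\qquad \big(F-\E[F\mid\cF_0]\big)A,\qquad (F\circ T)\,U_0^*AU_0-FA .
\end{equation}
Here $A\in\Psi^0$ is deterministic and self-adjoint, and $F$ is a bounded real function of finitely many of the $X_i$.

\begin{lemma}\label{lem:HB}
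There exists $Z\in\mathcal{Z}$ with $\E\min\spec Z>0$.
\end{lemma}

\begin{proof}
Suppose not. Then the sublinear functional $Z\mapsto\E\max\spec Z$, defined on the self-adjoint part of the Bochner space $L^1(\PP;\fA)$, is nonnegative on $\mathcal{Z}$. By the Hahn--Banach theorem there is a linear functional $\mathcal{L}$ that vanishes on $\mathcal{Z}$ and satisfies
\[
\E\min\spec Z\leq\mathcal{L}(Z)\leq\E\max\spec Z\qquad\text{for all }Z.
\]
For each self-adjoint $A\in\fA$, the map $F\mapsto\mathcal{L}(FA)$ is a bounded functional on $L^1(\PP)$. It therefore equals $\E[F\omega(A)]$ for a random variable $\omega(A)$ with values in $[\min\spec A,\max\spec A]$. Choosing these variables on a countable dense rational subspace and extending by continuity, we obtain a random state $\omega$. The identity $\mathcal{L}(Z)=\E\,\omega(Z)$ holds for simple $Z$, and hence for all $Z$.

Since $\mathcal{L}$ vanishes on the first type in \eqref{eq:types}, the variable $\omega(A)-\E[\omega(A)\mid\cP_0]$ is orthogonal to every $F$. Thus $\omega$ is $\cP_0$-measurable. The second type shows in the same way that $\omega$ is $\cF_0$-measurable. The third type gives
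\[
\E\big[(F\circ T)\,\omega(U_0^*AU_0)\big]=\E[F\omega(A)]=\E\big[(F\circ T)\,(\omega\circ T)(A)\big],
\]
so $\omega$ is equivariant. This contradicts \eqref{eq:nostate}.
\end{proof}

The next lemma says that diffusion changes the value of an observable only in proportion to the energy it dissipates. This is why our constants do not depend on $\nu$.

\begin{lemma}\label{lem:diffusion}
If $A\in\Psi^0$ is self-adjoint and $f$ solves \eqref{eq:main}, then
\[
\big|\langle Af(1),f(1)\rangle-\langle U_0^*AU_0f(0),f(0)\rangle\big|\leq e^{2\Lambda}\|A\|_{H^1\to H^1}\big(\|f(0)\|^2-\|f(1)\|^2\big).
\]
\end{lemma}

\begin{proof}
By density we may assume that $f(0)$ is smooth. With $R_t=S_0(1,t)$ we have $\partial_t(R_tf)=\nu R_t\Delta f$. Hence
\[
\big|\partial_t\langle AR_tf,R_tf\rangle\big|=2\nu\big|\mathrm{Re}\langle R_t^*AR_tf,\Delta f\rangle\big|\leq2\nu e^{2\Lambda}\|A\|_{H^1\to H^1}\|\nabla f\|^2 .
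\]
It remains to integrate in time and use \eqref{eq:energy}.
\end{proof}

We now set up the entropy estimate. Let $c,\kappa\in(0,1)$ and $\varepsilon\in(0,c]$, and let $G\in\cP_{N+L}$ be contained in $\{r_N\leq e^{\varepsilon N}\}$. Let $g$ be a packet at time $0$ of mass $m$ and height $\lambda$. For $0\leq i\leq j\leq N$ put
\[
g_j=S_\nu(j)g,\qquad \cG_i=\sigma(X_{[i,N+L)}),\qquad \alpha_{i,j}=\E[\one_G\,g_j\otimes g_j\mid\cG_i],\qquad \alpha_j=\alpha_{j,j}.
\]
Since $S_\nu(j,i)$ is $\cG_i$-measurable,
\begin{equation}\label{eq:alpha}
\alpha_{i,j}=S_\nu(j,i)\,\alpha_i\,S_\nu(j,i)^*,\qquad \alpha_j=\E[\alpha_{i,j}\mid\cG_j].
\end{equation}
By \eqref{eq:height} and \eqref{eq:alpha}, all these operators lie between $0$ and $e^{\varepsilon N}\lambda\,\mathrm{Id}$. Their expected traces are at most $m$. Let $\Pi$ be the spectral projection of $\alpha_N$ for the interval $(e^{-cN}\lambda,\infty)$. Our aim is to exclude the possibility that
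\begin{equation}\label{eq:nospread}
\E\tr(\Pi\alpha_N)>(1-\kappa)m .
\end{equation}

\begin{lemma}\label{lem:entropy}
Suppose that \eqref{eq:nospread} holds, and that $N$ is large in terms of $c$ and $\kappa$. Then for $1\leq K\leq N$,
\[
\sum_{j=K}^N\E\|\alpha_{j-K,j}-\alpha_j\|_1\leq\big(4\kappa+2\sqrt{5cK}\big)Nm .
\]
\end{lemma}

We prove this at the end of the subsection, and first use it to obtain the splitting.

\begin{proof}[Proof of Lemma \ref{lem:split}]
\emph{Step 1: the typical event.} By Lemma \ref{lem:HB} we may fix $Z\in\mathcal{Z}$ with $\E\min\spec Z=3$, written as a finite sum of terms of the types \eqref{eq:types}. Choose $K\geq\max(L,1)$ so that every $F$ in this sum is a function of $X_{[-K,K)}$. Let $Z_k$ be the operator obtained from $Z$ by replacing $\cF_0$ with $\sigma(X_{[0,k)})$. By martingale convergence, $\E\|Z_k-Z\|\to0$.

Let $C_*$ be the sum of $2\|F\|_{L^\infty}\|A\|$ over all the terms, so that $\|Z_k\|\leq C_*$. Choose $M$ with $C_*\PP(\Lambda>M)\leq1$. For $j$ in $\mathcal{J}=\{K,\dots,N-K-1\}$, put
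\[
Z^{(j)}=\big(Z_{N+L-j}-C_*\one_{\{\Lambda>M\}}\mathrm{Id}\big)\circ T^j,\qquad z_j=\min\spec Z^{(j)} .
\]
The $z_j$ are $\cP_{N+L}$-measurable and satisfy $|z_j|\leq2C_*$. By the ergodic theorem and the convergence of $Z_k$, the average $N^{-1}\sum_{j\in\mathcal{J}}z_j$ converges in $L^1$ to $3-C_*\PP(\Lambda>M)\geq2$. The events
\[
G_N=\Big\{\sum_{j\in\mathcal{J}}z_j\geq N\Big\}
\]
therefore have probability tending to one. In the rest of the proof, $C$ denotes a constant that depends only on the chosen representation of $Z$ and on $K$ and $M$.

\emph{Step 2: a lower bound.} Suppose that \eqref{eq:nospread} holds. Then $\E[\one_G\|g_N\|^2]=\E\tr\alpha_N\geq(1-\kappa)m$, and consequently
\begin{equation}\label{eq:loss}
\E\big[\one_{G^c}\|g\|^2\big]+\E\big[\one_G(\|g\|^2-\|g_N\|^2)\big]\leq\kappa m .
\end{equation}
Consider the quantity
\[
Q=\E\Big[\one_G\sum_{j\in\mathcal{J}}\langle Z^{(j)}g_j,g_j\rangle\Big].
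\]
Since $\|g_j\|$ is nonincreasing in $j$,
\[
\langle Z^{(j)}g_j,g_j\rangle\geq z_j\|g_j\|^2\geq z_j\|g_N\|^2-2C_*\big(\|g\|^2-\|g_N\|^2\big).
\]
The definition of $G_N$ and \eqref{eq:loss} now give
\begin{equation}\label{eq:lower}
Q\geq(1-C\kappa)Nm .
\end{equation}

\emph{Step 3: an upper bound.} We estimate the contribution of each term of $Z$ to $Q$, writing $F_j=F\circ T^j$.

A term of the first type contributes
\[
\sum_{j\in\mathcal{J}}\E\big[\one_G\,(F_j-\E[F_j\mid\cP_j])\,\langle Ag_j,g_j\rangle\big].
\]
Since $j\geq L$, the vector $g_j$ is $\cP_j$-measurable, so each summand would vanish without the factor $\one_G$. By \eqref{eq:loss}, the sum is at most $C\kappa Nm$.

In a term of the second type, the coefficient is $F_j-\E[F_j\mid\cG_j]$. It is $\cG_{j-K}$-measurable and has zero mean given $\cG_j$. The contribution therefore equals
\[
\sum_{j\in\mathcal{J}}\E\Big[\big(F_j-\E[F_j\mid\cG_j]\big)\tr\big(A(\alpha_{j-K,j}-\alpha_j)\big)\Big].
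\]
By Lemma \ref{lem:entropy}, this is at most $C(\kappa+\sqrt c)Nm$.

A term of the third type contributes the expectation of $\one_G$ times
\[
\sum_{j\in\mathcal{J}}\Big(F_{j+1}\langle U_j^*AU_jg_j,g_j\rangle-F_j\langle Ag_j,g_j\rangle\Big).
\]
If we replace $\langle U_j^*AU_jg_j,g_j\rangle$ by $\langle Ag_{j+1},g_{j+1}\rangle$, the sum telescopes and is at most $C\|g\|^2$. When $\Lambda\circ T^j\leq M$, Lemma \ref{lem:diffusion} bounds the error of this replacement by $C(\|g_j\|^2-\|g_{j+1}\|^2)$, and these bounds add up to at most $C\|g\|^2$. When $\Lambda\circ T^j>M$, the error is at most $2\|F\|_{L^\infty}\|A\|\|g_j\|^2$. Summed over all the terms, these errors are absorbed by the multiple of the identity subtracted in $Z^{(j)}$.

Altogether,
\begin{equation}\label{eq:upper}
Q\leq C\big(\kappa+\sqrt c+N^{-1}\big)Nm .
\end{equation}

\emph{Step 4: conclusion.} Fix $c$ and $\kappa$ so small that \eqref{eq:lower} and \eqref{eq:upper} are incompatible for all large $N$. These choices do not depend on $\nu$, $\varepsilon$, $g$, $m$ or $\lambda$. For such $N$, \eqref{eq:nospread} is false. Set
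\[
g'=\one_G\Pi g_N,\qquad g''=\one_G(\mathrm{Id}-\Pi)g_N .
\]
Both vectors are $\cP_{N+L}$-measurable. Since $\Pi$ is measurable with respect to $\cG_N=\sigma(X_{[N,N+L)})$,
\begin{align*}
\E[g'\otimes g'\mid\cG_N]&=\Pi\alpha_N\leq e^{\varepsilon N}\lambda\,\mathrm{Id},\\
\E[g''\otimes g''\mid\cG_N]&=(\mathrm{Id}-\Pi)\alpha_N\leq e^{-cN}\lambda\,\mathrm{Id}.
\end{align*}
Finally, $\E\|g'\|^2=\E\tr(\Pi\alpha_N)\leq(1-\kappa)m$ and $\E\|g''\|^2\leq m$.
\end{proof}

It remains to prove the entropy estimate. We use the identity behind Klein's inequality. Let $\alpha,\beta\geq0$ be of trace class, with orthonormal eigenbases $(\varphi_k)$, $(\psi_l)$ and eigenvalues $(a_k)$, $(b_l)$. Let $\chi$ be convex and nondecreasing on $[0,\infty)$, with $\chi(0)=0$ and right derivative $\chi'$. Expanding the traces gives
\begin{multline}\label{eq:Klein}
\tr\chi(\beta)-\tr\chi(\alpha)-\tr\big(\chi'(\alpha)(\beta-\alpha)\big)\\
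=\sum_{k,l}|\langle\varphi_k,\psi_l\rangle|^2\big(\chi(b_l)-\chi(a_k)-\chi'(a_k)(b_l-a_k)\big),
\end{multline}
where all the sums converge absolutely and every summand is nonnegative.

\begin{proof}[Proof of Lemma \ref{lem:entropy}]
Apply \eqref{eq:Klein} with $\beta=\alpha_{i,j}$ and $\alpha=\alpha_j$. By the second identity in \eqref{eq:alpha}, the term containing $\beta-\alpha$ has zero expectation. By the first identity and the min-max principle, the eigenvalues of $\alpha_{i,j}$ are at most the corresponding eigenvalues of $\alpha_i$. Hence
\begin{equation}\label{eq:monotone}
\E\tr\chi(\alpha_j)\leq\E\tr\chi(\alpha_{i,j})\leq\E\tr\chi(\alpha_i)\qquad\text{for }0\leq i\leq j\leq N .
\end{equation}
We use this for two choices of $\chi$. Put
\[
\tau_1=e^{-2cN}\lambda,\qquad \tau_2=e^{-3cN}\lambda,\qquad q(x)=\sqrt{x+\tau_2}-\sqrt{\tau_2}.
\]

First take $\chi(x)=(x-\tau_1)_+$. For $x>e^{-cN}\lambda$ we have $\chi(x)\geq(1-e^{-cN})x$. Therefore \eqref{eq:nospread} and \eqref{eq:monotone} give $\E\tr\chi(\alpha_{i,j})\geq(1-\kappa-e^{-cN})m$ for all $i\leq j$. Since $\min(x,\tau_1)=x-\chi(x)$, it follows that
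\[
\E\tr\min(\alpha_{i,j},\tau_1)\leq(\kappa+e^{-cN})m .
\]
Furthermore,
\[
0\leq x-q(x)^2=2\sqrt{\tau_2}\,q(x)\leq\min\big(x,2\sqrt{\tau_2x}\big)\leq\min(x,\tau_1)+2e^{-cN/2}x .
\]
For large $N$ we conclude that
\begin{equation}\label{eq:small}
\E\|\alpha_{i,j}-q(\alpha_{i,j})^2\|_1\leq2\kappa m\qquad\text{for }0\leq i\leq j\leq N.
\end{equation}

Next take $\chi(x)=(x+\tau_2)\log(1+x/\tau_2)-x$, and put $\mathcal{E}_j=\E\tr\chi(\alpha_j)$. We have $0\leq\chi(x)\leq x\log(1+x/\tau_2)$ and $\alpha_0\leq e^{cN}\lambda\,\mathrm{Id}$. For large $N$ this gives
\[
0\leq\mathcal{E}_N\leq\dots\leq\mathcal{E}_0\leq m\log(1+e^{4cN})\leq5cNm .
\]
The inequality $\log y\geq2(1-y^{-1/2})$ yields
\[
\chi(b)-\chi(a)-\chi'(a)(b-a)=(b+\tau_2)\log\frac{b+\tau_2}{a+\tau_2}-(b-a)\geq\big(q(b)-q(a)\big)^2 .
\]
The right side of \eqref{eq:Klein} is thus at least $\|q(\beta)-q(\alpha)\|_2^2$. Combining this with \eqref{eq:monotone}, we find
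\begin{equation}\label{eq:HS}
\sum_{j=K}^N\E\|q(\alpha_{j-K,j})-q(\alpha_j)\|_2^2\leq\sum_{j=K}^N(\mathcal{E}_{j-K}-\mathcal{E}_j)\leq5cKNm .
\end{equation}

Finally, we have
\[
\|q(\beta)^2-q(\alpha)^2\|_1\leq\|q(\beta)-q(\alpha)\|_2\big(\|q(\beta)\|_2+\|q(\alpha)\|_2\big),
\]
and $\E\|q(\alpha_{i,j})\|_2^2\leq m$. The Cauchy--Schwarz inequality and \eqref{eq:HS} therefore give
\[
\sum_{j=K}^N\E\|q(\alpha_{j-K,j})^2-q(\alpha_j)^2\|_1\leq2\sqrt{5cK}\,Nm .
\]
Adding the two errors \eqref{eq:small} for each $j$ completes the proof.
\end{proof}

\subsection{Proofs of Theorems \ref{thm:CM} and \ref{thm:P}}\label{sec:applications}
Both results use the following observation about a single shear.

\begin{lemma}\label{lem:shear}
Let $\Phi(x)=x+w(x_j)e_i$, where $i\neq j$ and $w$ is smooth with finitely many critical points. Then every finite-dimensional $U_\Phi$-invariant subspace of $L^2_0$ consists of functions that do not depend on $x_i$. Moreover, every finite $\widehat\Phi$-invariant measure on $S^*\T^d$ is supported in $\{w'(x_j)\xi_i=0\}$.
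\end{lemma}

\begin{proof}
On the $k$-th Fourier mode in $x_i$, the operator $U_\Phi$ is multiplication by $e^{-ikw(x_j)}$. The level sets of $w$ are finite, so this operator has no eigenvectors when $k\neq0$. A finite-dimensional invariant subspace is spanned by eigenvectors, which proves the first claim.

After $n$ iterations, the covector $\xi$ is proportional to $\xi-nw'(x_j)\xi_ie_j$. A point with $w'(x_j)\xi_i\neq0$ is therefore not recurrent, and the second claim follows from the Poincar\'e recurrence theorem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:CM}]
\emph{Step 1: choice of the shifts.} Write $e^{a\sigma_j}$ for the time-$a$ map of $\sigma_j$. By (H) and \eqref{eq:state}, no state is invariant under all of these maps. The set of states is weak-$*$ compact, and $(\Phi,\omega)\mapsto\Phi_*\omega$ is continuous. Hence there is a $k$ for which no state is invariant under all the maps $e^{2^{-k}\sigma_j}$. Indeed, otherwise a limit state would be invariant for all dyadic times, and so for all times. After rescaling the $\sigma_j$ we may take $k=0$. The same compactness argument gives $C^\infty$ neighbourhoods $\mathcal{O}_j$ of $e^{\sigma_j}$ such that volume-preserving maps $\Xi_1\in\mathcal{O}_1,\dots,\Xi_J\in\mathcal{O}_J$ never have a common invariant state.

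Let $\Phi[u]$ be the flow map of $u$ from time $0$ to time $1$. For $\eta<1$ put
\[
\Xi_j^\pm=\Phi[u]^{-1}\circ\Phi[u\pm h\sigma_j].
\]
This map depends only on the restriction of $u$ to $(0,\eta)$. As $\eta\to0$, the norm of $u$ in $L^1(0,\eta;C^k)$ tends to zero for each $k$. The same is true after pulling $u$ back by the flow of $\pm h\sigma_j$, because $0\leq\int_0^th\leq1$. Hence $\Xi_j^\pm\to e^{\pm\sigma_j}$ in $C^\infty$ almost surely. Fix $\eta$ and $h$ such that, with positive probability,
\begin{equation}\label{eq:near}
\Xi_j^+\in\mathcal{O}_j\quad\text{and}\quad(\Xi_j^-)^{-1}\in\mathcal{O}_j\qquad\text{for all }j.
\end{equation}

\emph{Step 2: a driving sequence.} Choose smooth fields $\sigma_j^*$ with $\int\sigma_i\cdot\sigma_j^*=\delta_{ij}$. Let $\zeta_{n,j}\in\{0,1\}$ be the parity of the integer part of $\int_n^{n+1}\!\int u\cdot\sigma_j^*\dd x\dd t$, and set
\[
\bar u=u-\sum_{n,j}\zeta_{n,j}\,h(t-n)\sigma_j,\qquad X_n=\big(\bar u(\cdot+n),(\zeta_{n,j})_j\big).
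\]
The sequence $X$ is stationary and ergodic, and it drives $u$. It has the form \eqref{eq:digits}, so \eqref{eq:memory} holds.

The map $\Theta_ju=u+(1-2\zeta_{0,j})h\sigma_j$ flips the digit $\zeta_{0,j}$, and it changes neither $\bar u$ nor any other digit. By the assumed equivalence of laws, preimages of null sets under $\Theta_j$ are null.

Suppose that $\omega$ is a shared equivariant state. Then $\omega$ is a function of $\bar u$ and of the digits with $n<0$, while $\omega\circ T$ is a function of $\bar u$ and of the digits with $n\geq1$. Almost surely, neither is changed by $\Theta_j$. Equivariance at $u$ and at $\Theta_ju$ thus gives
\[
\Phi[u]_*\omega=\omega\circ T=\Phi[\Theta_ju]_*\omega .
\]
So for each $j$ the state $\omega$ is invariant under $\Xi_j^+$ or under $\Xi_j^-$. This is impossible on the event \eqref{eq:near}. Hence \eqref{eq:nostate} holds, and Theorem \ref{thm:main} applies.

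\emph{Step 3: case} (i). Let $\mu$ be a common invariant probability measure on $S^*\T^d$. The lifted flows commute with dilations of $\xi$, so they preserve the measure $\mu\otimes\mathrm{d}|\xi|/|\xi|$ on $T^*\T^d\setminus0$. They also preserve Lebesgue measure. The first measure, viewed as a distribution, is therefore annihilated by the lifted fields and by their brackets, and so it is constant. But it is nonzero and homogeneous of degree $-d$ in $\xi$, which is a contradiction.

Now let $V\neq\{0\}$ be a common invariant finite-dimensional subspace. Passing to real and imaginary parts, we may take $V$ to be a real space of real functions. The operators $\sigma_j\cdot\nabla$ and their brackets map $V$ into itself and span all directions, so $V\subset C^\infty$. The function
\[
(x,\xi)\mapsto\inf\{\|f\|:\ f\in V,\ \nabla f(x)=\xi\}\in(0,\infty]
\]
on $T^*\T^d\setminus0$ is invariant, homogeneous of degree one, and finite somewhere. By Chow's theorem the lifted flows act transitively, so this function is constant. This is again a contradiction.

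\emph{Step 4: case} (ii). By Lemma \ref{lem:shear}, a common invariant finite-dimensional subspace of $L^2_0$ consists of constants, so it is trivial.

Suppose that $\mu$ is a common invariant probability measure. Its support is invariant, and by Lemma \ref{lem:shear} we have $w_i'(x_{i+1})\xi_i=0$ there for every $i$. The covector $\xi$ is therefore constant along the orbit of any point of the support under the group generated by the flows. Fix such an orbit, which is connected, and an index $i$ with $\xi_i\neq0$.

On this orbit $x_{i+1}$ is a critical point of $w_i$, so it is constant. The field $\sigma_{i+1}$ must then vanish on the orbit. Hence $x_{i+2}$ is one of the finitely many zeros of $w_{i+1}$, and it is constant too. Continuing around the cycle, we find that $x$ is a common zero of all the $\sigma_j$ with $w_i'(x_{i+1})=0$. This was excluded.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:P}]
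If $\varrho$ is a counting measure, let $X_n=(\theta_n,\theta_n')$. If $\varrho$ is Lebesgue measure, write each phase as a remainder in $[0,2\pi/3)$ plus $2\pi/3$ times a digit in $\{0,1,2\}$. In this case, let $X_n$ consist of the whole sequence of remainders, shifted by $n$, and of the two digits at time $n$. In both cases $X$ has the form \eqref{eq:digits}. By assumption, cyclically permuting the values of a single phase in the first case, or of a single digit in the second, preserves null sets.

Let $\Xi_\theta$ and $\Xi'_{\theta'}$ be the horizontal and vertical shear maps, so that $\Phi_0=\Xi'_{\theta_0'}\circ\Xi_{\theta_0}$. Suppose that $\omega$ is a shared equivariant state. As in the previous proof, $(\Phi_0)_*\omega$ does not change when one of the two phases at time $0$ is modified in this way. The state $\omega'=(\Xi_{\theta_0})_*\omega$ is therefore invariant under
\[
\Xi_\theta\circ\Xi_{\theta_0}^{-1}\qquad\text{and}\qquad(\Xi'_{\theta_0'})^{-1}\circ\Xi'_{\theta'}
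\]
for two distinct values $\theta\neq\theta_0$ and two distinct values $\theta'\neq\theta_0'$.

The first of these maps is a horizontal shear whose profile has derivative
\[
\tfrac12\mathsf{A}\,\mathrm{Re}\big((e^{i\theta}-e^{i\theta_0})e^{ix_2}\big).
\]
Three distinct points of a circle are not collinear, so the two horizontal profiles have no common critical point. The same holds for the two vertical profiles. Let $(\rho,\mu)$ be the decomposition \eqref{eq:state} of $\omega'$. By Lemma \ref{lem:shear}, $\mu$ is supported in $\{\xi_1=\xi_2=0\}=\emptyset$, and every eigenspace of $\rho$ with a positive eigenvalue consists of constants of zero mean. Thus $\omega'=0$, which is absurd. Hence \eqref{eq:nostate} holds, and Theorem \ref{thm:main} applies.
\end{proof}

\begin{thebibliography}{BBPS22}

\bibitem[ACF26]{ACF26} A. Agresti, W. Cooperman, and P. Flynn. Stability of negative-regularity mixing and applications to stochastic fluids. arXiv:2611.03519, 2026.

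\bibitem[AV10]{AV10} A. Avila and M. Viana. Extremal Lyapunov exponents: an invariance principle and applications. \emph{Invent. Math.} 181, 2010.

\bibitem[BBPS21]{BBPS21} J. Bedrossian, A. Blumenthal, and S. Punshon-Smith. Almost-sure enhanced dissipation and uniform-in-diffusivity exponential mixing for advection-diffusion by stochastic Navier--Stokes. \emph{Probab. Theory Related Fields} 179, 2021.

\bibitem[BBPS22]{BBPS22} J. Bedrossian, A. Blumenthal, and S. Punshon-Smith. Almost-sure exponential mixing of passive scalars by the stochastic Navier--Stokes equations. \emph{Ann. Probab.} 50, 2022.

\bibitem[BCZ17]{BCZ17} J. Bedrossian and M. Coti Zelati. Enhanced dissipation, hypoellipticity, and anomalous small noise inviscid limits in shear flows. \emph{Arch. Ration. Mech. Anal.} 224, 2017.

\bibitem[BCZG23]{BCZG23} A. Blumenthal, M. Coti Zelati, and R. S. Gvalani. Exponential mixing for random dynamical systems and an example of Pierrehumbert. \emph{Ann. Probab.} 51, 2023.

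\bibitem[Bek90]{Bek90} M. E. B. Bekka. Amenable unitary representations of locally compact groups. \emph{Invent. Math.} 100, 1990.

\bibitem[BFPS24]{BFPS24} J. Bedrossian, P. Flynn, and S. Punshon-Smith. Negative regularity mixing for random volume preserving diffeomorphisms. arXiv:2410.19251, 2024.

\bibitem[CIS25]{CIS25} W. Cooperman, G. Iyer, and S. Son. A Harris theorem for enhanced dissipation, and an example of Pierrehumbert. \emph{Nonlinearity} 38, 2025.

\bibitem[CKRZ08]{CKRZ08} P. Constantin, A. Kiselev, L. Ryzhik, and A. Zlato\v{s}. Diffusion and mixing in fluid flow. \emph{Ann. of Math.} 168, 2008.

\bibitem[Coo23]{Coo23} W. Cooperman. Exponential mixing by shear flows. \emph{SIAM J. Math. Anal.} 55, 2023.

\bibitem[CR24]{CR24} W. Cooperman and K. Rowan. Exponential scalar mixing for the 2D Navier--Stokes equations with degenerate stochastic forcing. arXiv preprint, 2024.

\bibitem[DD25]{DD25} J. DeWitt and D. Dolgopyat. Conservative coexpanding on average diffeomorphisms. arXiv:2503.06855, 2025.

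\bibitem[DDZ26]{DDZ26} J. DeWitt, D. Dolgopyat, and Z. Zhang. Ergodicity of (co)expanding on average random dynamical systems. arXiv:2605.21199, 2026.

\bibitem[DKK04]{DKK04} D. Dolgopyat, V. Kaloshin, and L. Koralov. Sample path properties of the stochastic flows. \emph{Ann. Probab.} 32, 2004.

\bibitem[Fur63]{Fur63} H. Furstenberg. Noncommuting random products. \emph{Trans. Amer. Math. Soc.} 108, 1963.

\bibitem[G\'er91]{Ger91} P. G\'erard. Microlocal defect measures. \emph{Comm. Partial Differential Equations} 16, 1991.

\bibitem[H\"or85]{Hor85} L. H\"ormander. \emph{The Analysis of Linear Partial Differential Operators III}. Springer, 1985.

\bibitem[Kot84]{Kot84} S. Kotani. Ljapunov indices determine absolutely continuous spectra of stationary random one-dimensional Schr\"odinger operators. In \emph{Stochastic Analysis (Katata/Kyoto, 1982)}. North-Holland, 1984.

\bibitem[Led86]{Led86} F. Ledrappier. Positivity of the exponent for stationary sequences of matrices. In \emph{Lyapunov Exponents (Bremen, 1984)}, Lecture Notes in Math. 1186. Springer, 1986.

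\bibitem[Mel26]{Mel26} L. Melzi. Optimal mixing and enhanced dissipation for a smooth velocity field in any spatial dimension. arXiv:2609.32535, 2026.

\bibitem[Pie94]{Pie94} R. T. Pierrehumbert. Tracer microstructure in the large-eddy dominated regime. \emph{Chaos Solitons Fractals} 4, 1994.

\bibitem[See65]{See65} R. T. Seeley. Integro-differential operators on vector bundles. \emph{Trans. Amer. Math. Soc.} 117, 1965.

\bibitem[Tar90]{Tar90} L. Tartar. $H$-measures, a new approach for studying homogenisation, oscillations and concentration effects in partial differential equations. \emph{Proc. Roy. Soc. Edinburgh Sect. A} 115, 1990.

\bibitem[Vil24]{Vil24} D. Villringer. Enhanced dissipation via the Malliavin calculus. arXiv preprint, 2024.

\end{thebibliography}

\end{document}
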